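\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dec}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{\textbf{Asymptotic enumeration of labelled and unlabelled\\ bipartite planar graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotic number of bipartite planar graphs with $n$ vertices. It has the form $g\,n^{-7/2}\gamma^n n!$ for labelled graphs and $\tilde g\,n^{-7/2}\tilde\gamma^n$ for graphs considered up to isomorphism. The class is block-stable but not subcritical. Nevertheless, in both models a uniform random graph has a giant component, and the remaining fragments converge to a Boltzmann distributed finite graph. The proof combines a rational parametrisation of the Ising model on $3$-connected planar maps with positivity arguments that locate the singularity without numerical calculations.
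\end{abstract}

\section{Introduction and main results}

A class of graphs is block-stable if membership is decided by the blocks of a graph. Such classes are well understood when they are subcritical. Their counting sequences then have the polynomial factor $n^{-5/2}$, as shown by Drmota, Fusy, Kang, Kraus and Ru\'e~\cite{DFKKR}, and their typical connected members converge to the Brownian tree. The latter is due to Panagiotou, Stufler and Weller~\cite{PSW} for labelled graphs and to Stufler~\cite{S17} for unlabelled unrooted graphs. Under the same tree-like assumption, it is shown in~\cite{S17} that a random unlabelled graph consists of a giant component and a finite remainder, and it is conjectured there that this conclusion does not depend on the assumption.

Beyond the subcritical regime, precise results have been obtained class by class. Gim\'enez and Noy~\cite{GN} counted labelled planar graphs, building on work by Bender, Gao and Wormald~\cite{BGW}. In the unlabelled setting, Stufler~\cite{S26} recently treated cubic planar graphs. Both results start from a classical formula for the $3$-connected members of the class.

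Bipartite planar graphs have resisted this approach. The existence of a growth constant follows by superadditivity~\cite{MSW}, but the asymptotic enumeration has remained open even in the labelled case, see Noy, Requil\'e and Ru\'e~\cite{NRR20}. The difficulty is that the $3$-connected components of a bipartite graph need not be bipartite. One has to count $3$-connected planar maps with an arbitrary $2$-colouring of the vertices, and keep track of vertices, monochromatic edges and bichromatic edges at the same time. This is an Ising model with three parameters. The closest earlier work is~\cite{NRR24}, where the solution of the Ising model by Bernardi and Bousquet-M\'elou~\cite{BBM} is used to count $3$-connected bipartite maps by their number of edges. We take the passage through the Ising model from there. Our main result solves the problem for graphs, both labelled and unlabelled.

\begin{theorem}\label{te:main}
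Let $g_n$ and $c_n$ be the numbers of bipartite planar graphs and of connected bipartite planar graphs on the vertex set $\{1,\dots,n\}$. Let $\tilde g_n$ and $\tilde c_n$ be the corresponding numbers of isomorphism classes. There are constants $g>c>0$, $\tilde g>\tilde c>0$ and $\gamma,\tilde\gamma>1$ such that
\begin{align*}
g_n&\sim g\,n^{-7/2}\gamma^n n!, & c_n&\sim c\,n^{-7/2}\gamma^n n!,\\
\tilde g_n&\sim \tilde g\,n^{-7/2}\tilde\gamma^n, & \tilde c_n&\sim \tilde c\,n^{-7/2}\tilde\gamma^n.
\end{align*}
\end{theorem}

The proof yields explicit equations for the labelled critical point. Solving them numerically in Section~\ref{sec:const} gives
\[
\gamma\approx 10.205,
\]
compared with $27.227$ for all planar graphs~\cite{GN}. This evaluation is not certified, and no proof depends on it. We do not evaluate $\tilde\gamma$.

As in~\cite{BGW,GN}, we show that a singularity of the $3$-connected level is inherited by networks, blocks and connected graphs. For this one has to exclude branch points at each level, which is usually done by evaluating explicit functions. We replace these evaluations by a single positivity statement. The exact solution shows that a certain symmetric $2\times2$ matrix $M$ never degenerates before the singularity is reached. Hence $M$ stays positive definite, and this implies all the inequalities we need. The inequalities leave enough room to absorb the contributions of automorphisms, so one argument covers both models.

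We will see that the series of rooted blocks is evaluated exactly at its singularity. Thus the tree-like assumption of~\cite{S17} fails for this class. The conclusion on components conjectured there holds all the same.

\begin{corollary}\label{co:frag}
Delete a largest component from a uniform random unlabelled bipartite planar graph with $n$ vertices. The remaining graph converges in distribution to a finite random graph, which takes each unlabelled bipartite planar graph $F$ (including the empty one) with probability proportional to $\tilde\gamma^{-|F|}$. In the labelled model the same holds with weights $\gamma^{-|F|}/|\Aut F|$.
\end{corollary}

\section{The decomposition of bipartite planar graphs}\label{sec:dec}

\subsection{Cycle index sums}

We set $\kappa=0$ in the labelled case and $\kappa=1$ in the unlabelled case. Let $G(z)$, $C(z)$ and $A(z)$ count bipartite planar graphs, connected ones, and vertex-rooted connected ones. These series are exponential if $\kappa=0$ and ordinary if $\kappa=1$. The radius of convergence $\rho$ of $A$ is positive, since there are only exponentially many unlabelled planar graphs. It is less than $1$, since the class contains all trees.

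Consider a class $F$ of graphs, possibly with distinguished vertices that are not counted and that all automorphisms have to fix. With $Z_F$ its cycle index sum~\cite{BLL}, we write
\[
F(x,z)=Z_F(x,\kappa A(z^2),\kappa A(z^3),\dots),\qquad F\dec z=F(A(z),z).
\]
Thus $x$ marks the vertices fixed by an automorphism, as in~\cite{DFKKR,S17}. If $\kappa=0$, then $F(x,z)$ is the exponential generating series of $F$. In both cases $F\dec z$ counts \emph{decorated} objects, in which each non-distinguished vertex is identified with the root of a connected bipartite planar graph. The value of $\partial_xF$ at $x=A(z)$ counts decorated objects with one further marked vertex, which is left undecorated.

Let $B(x,z)$ be the series of $2$-connected bipartite planar graphs, including $K_2$, and put $\beta=\partial_xB$. The block decomposition and the dissymmetry theorem~\cite[Ch.~4]{BLL} give
\begin{equation}\label{eq:block}
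A=z\exp\big(\beta(A,z)+e(z)\big),\qquad C=A-A\,\beta(A,z)+B(A,z),\qquad G=\exp\Big(C+\kappa\sum_{k\ge2}\frac{C(z^k)}k\Big),
\end{equation}
where $e(z)=\kappa\sum_{k\ge2}\beta\dec{z^k}/k$.

\subsection{Networks}

A \emph{network} is a connected bipartite graph with two ordered poles that is $2$-connected and planar once the poles are joined by an edge. Its \emph{type} $i\in\{0,1\}$ is the parity of the distance between the poles. Series of networks are therefore pairs $F=(F_0,F_1)$. We multiply pairs as elements of the group algebra of $\mathbb Z/2\mathbb Z$, so that
\[
(FF')_\pm=F_\pm F'_\pm,\qquad F_\pm:=F_0\pm F_1.
\]

A \emph{coloured map} is a planar map whose vertices are black or white, with no constraint on neighbours. An edge has type $0$ if it is monochromatic and type $1$ otherwise. Root vertices are always black. Let $T_i(x,D_0,D_1)$ count $3$-connected coloured maps rooted at an oriented edge of type $i$. Here $x$ marks the vertices not on the root edge and $D_j$ marks the non-root edges of type $j$. Let $\cT(x,D_0,D_1)$ be the exponential generating series of $3$-connected planar graphs with a colouring up to exchange of the colours, with all vertices and edges marked. By Whitney's theorem,
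\begin{equation}\label{eq:TT}
\partial\cT/\partial D_i=x^2T_i/4.
\end{equation}
In particular, the matrix $T'=(\partial T_i/\partial D_j)_{i,j}$ is symmetric. A $3$-connected graph has at least $6$ edges, and its numbers $V$ of vertices and $E$ of edges satisfy $V\le 2E/3$. Hence, coefficientwise,
\begin{equation}\label{eq:euler}
T'D\ge5T,\qquad T'D\ge x\,\partial_xT.
\end{equation}

Every network is a single edge, a series composition, a parallel composition, or an $h$-network. The latter is obtained from an edge-rooted $3$-connected graph by deleting the root edge and substituting networks for all other edges~\cite{Walsh,GLLW}. The result is bipartite precisely when the types of these networks come from a colouring. Let $D,S,N,H$ be the series of all networks, series networks, non-series networks and $h$-networks. A bar denotes the analogous series for automorphisms that exchange the poles. For $\kappa=0$ all barred series are set to zero. For $\kappa=1$, Walsh's equations~\cite{Walsh,GLLW}, refined by type, read
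\begin{equation}\label{eq:net}
\begin{aligned}
D&=N+S, & \bar D&=\bar N+\bar S,\\
S&=xN^2/(1-xN), & \bar S_i&=D_+\dec{z^2}\big((1-i)x+A(z^2)\bar N_i\big),\\
H_i&=\tfrac12T_i(x,D)+K_i(x,D,\bar D,z), & \bar H_i&=\bar K_i(x,D,\bar D,z),\\
N_i&=(1+i)e^{S_i+H_i+e_i(z)}-1-S_i,\qquad & \bar N_i&=(1+i)e^{\bar S_i+\bar H_i+\bar e_i(z)}-1-\bar S_i.
\end{aligned}
\end{equation}
The factor $1+i$ accounts for an optional edge between the poles. The two terms of $\bar S_i$ describe palindromes with a vertex or a network in the middle. Further,
\[
e_i(z)=\sum_{k\ge2}\frac{(S_i+H_i)\dec{z^k}}k,\qquad
\bar e_i(z)=\sum_{k\ge3\text{ odd}}\frac{(\bar S_i+\bar H_i)\dec{z^k}}k+\sum_{k\text{ even}}\frac{(S_i+H_i)\dec{z^k}}k.
\]

To define $K_i$ and $\bar K_i$, let $\sigma$ be an automorphism of a $3$-connected coloured planar graph that preserves edge types. Its \emph{weight} is the product of the following factors.
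\begin{itemize}
\item A fixed vertex contributes $x$, and a cycle of $k\ge2$ vertices contributes $A(z^k)$.
\item An edge of type $j$ that is mapped to itself contributes $D_j$ if its ends are fixed, and $\bar D_j$ otherwise.
\item An orbit of $k\ge2$ edges of type $j$ contributes $D_j\dec{z^k}$ if $\sigma^k$ fixes their ends, and $\bar D_j\dec{z^k}$ otherwise.
\end{itemize}
The series $2K_i$ is the sum of weights over the maps counted by $T_i$ and the automorphisms $\sigma\ne\mathrm{id}$ fixing both ends of the root edge. The series $2\bar K_i$ is the sum over the automorphisms exchanging these ends. In both sums the root edge and its ends contribute no factor. Each map has at most one automorphism of the first kind and at most two of the second kind. Finally, $\cK$ is the sum of weights of all $\sigma\neq\mathrm{id}$ over unrooted unlabelled $3$-connected planar graphs with edge types coming from a colouring, each divided by the number of type-preserving automorphisms.

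For $\kappa=0$ the left column of~\eqref{eq:net} holds with $K_i=e_i=0$, and we put $\cK=0$. A decorated network is a connected graph with two marked vertices. So in both cases all series $F\dec z$ above converge for $|z|<\rho$, and $e,e_i,\bar e_i$ converge for $|z|<\sqrt\rho$.

\subsection{Blocks}

\begin{lemma}\label{le:diss}
We have $B=\cT+\cK+\Psi$, where $\Psi$ is the sum of $\sum_{\ell\ge3}x^\ell(N_+^\ell+N_-^\ell)/(4\ell)$ and a polynomial in $x$ and the series of~\eqref{eq:net}. The coefficients of this polynomial are power series in $z$ that converge for $|z|<\sqrt\rho$. Moreover, $\beta$ is the partial derivative of $\cT+\cK+\Psi$ in $x$ with the series of~\eqref{eq:net} held constant.
\end{lemma}

\begin{proof}
We follow Chapuy, Fusy, Kang and Shoilekova~\cite{CFKS}. A block other than $K_2$ has a canonical decomposition tree whose nodes are rings, multi-edges and $3$-connected graphs. By the dissymmetry theorem, its cycle index sum is obtained by adding the versions with a marked node and a marked tree edge, and subtracting the version with a marked oriented tree edge.

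A marked $3$-connected node gives $\cT+\cK$. A marked ring carries non-series networks of even total type, and the identity automorphism of the ring gives the displayed sum over $\ell$. Its rotations give a series in $z$ alone. Its reflections fix at most two vertices or edges, and give a polynomial in $x$ and $\bar N$. The coefficients of these terms are geometric and logarithmic series in $A(z^k)N_\pm\dec{z^k}$ with $k\ge2$, which converge for $|z|<\sqrt\rho$. A marked tree edge is a pair of networks glued at their poles. A marked multi-edge is a parallel composition from which the cases with at most two parts are removed. Both give polynomials.

For a vertex-rooted block, apply the same argument to the subtree of nodes that contain the root. In each term the root is then a vertex of the marked node or tree edge. This amounts to differentiating with respect to the explicit variable $x$.
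\end{proof}

\section{Coloured planar maps}\label{sec:maps}

In this section and the next, $x,D_0,D_1$ are independent variables. We set
\begin{equation}\label{eq:y}
N=\frac{D}{1+xD},\qquad S=D-N,\qquad \alpha_i=\frac{D_i}{1+D_i},\qquad y_i(x,D)=\alpha_i-S_i-T_i(x,D).
\end{equation}
Our aim is to parametrise $y$, and hence $T$.

\subsection{From general maps to $3$-connected maps}

Let $I_k$ count coloured maps, with loops and multiple edges allowed, that are rooted at a corner of a vertex of degree $k$. Each monochromatic edge has weight $\nu$, and each non-root vertex of degree $d$ has weight $xs^{-d}$. Let $I_0=1$ and
\[
c_0=\sum_{k\ge0}I_ks^{-k-1},\qquad c_1=\sum_{k\ge0}(k+1)I_ks^{-k-2}.
\]
(The counting sequence $c_n$ of Theorem~\ref{te:main} does not appear in Sections~\ref{sec:maps} and~\ref{sec:sing}.) Define $y$ and $D$ by
\begin{equation}\label{eq:yD}
y=(\nu c_0^2,c_0^2),\qquad c_1=y_1(1+D_0),\qquad sc_0=1+y_0+xy_0(1+D_0)+xy_1(1+D_1).
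\end{equation}
We claim that these series satisfy
\begin{equation}\label{eq:id}
y=y(x,D).
\end{equation}
This is Tutte's decomposition~\cite{Tutte}. The series $sc_0$ counts all rooted coloured maps, with an additional weight $s^{-2}$ per edge. Such a map is a vertex, or a non-separable map with a rooted map inserted in each corner. Hence an edge of type $i$ in the root block has weight $y_i$. Let $D_i$ count non-separable maps with at least two edges whose root edge, of type $i$, has been deleted. The root block is a loop, of weight $y_0$, or it contributes $xy_i(1+D_i)$. This is the last equation of~\eqref{eq:yD}. Contracting a monochromatic root edge that is not a loop shows $xy_0(1+D_0)=x\nu c_1$, which is the second equation. Parallel compositions of maps are ordered, so $D_i=y_i+S_i+D_i^2/(1+D_i)+T_i$. This is~\eqref{eq:id}.

\subsection{A rational parametrisation}

We use the planar solution of the two-matrix model. It goes back to Boulatov and Kazakov~\cite{BK}, and bijective treatments were given in~\cite{BMS,BDG}. For the following form see~\cite[Ch.~8]{Eynard} or~\cite{AB}, where it is stated for the dual maps and with separate weights for the two colours.

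\begin{theorem}[\cite{Eynard,AB}]\label{te:2mm}
Let $F_k$ count properly coloured planar maps rooted at a corner of a vertex of degree $k$, with weight $f$ per face and $t_d$ per non-root vertex of degree $d$. Let $\fa(\zeta)=\sum_{j\le1}\fa_j\zeta^j$ and $\fb(\zeta)=\fa(1/\zeta)$, where the $\fa_j$ are the unique formal power series in the $t_d$ such that $\fa_1$ has constant term $\sqrt f$ and
\begin{equation}\label{eq:2mm}
\fb-\sum_{d\ge1}t_d\,\fa^{d-1}=\frac{f}{\fa_1\zeta}+O(\zeta^{-2}).
\end{equation}
Then $F_k=[\zeta^{-1}]\,\fa^k\fa'\fb$.
\end{theorem}

Our parameters are $\theta=(\lambda,\tau,\nu)$. Put $r=\sqrt\tau$, $\mu=\lambda(1-\tau)$ and
\begin{align*}
X&=\mu(1-\nu\tau)-\tau(1-\nu^2), & Y&=\tau\big((\lambda-\nu)^2-1+2\lambda\nu\tau\big),\\
\Delta&=\lambda(1+\nu\tau)+(1+\nu)(1-\nu\tau), & Q&=(\lambda-\nu)X-\lambda\nu(1-\tau)^2-(1-\nu^2).
\end{align*}
With $\omega=-Y^{-1/2}$ and $b=-1-\tau(\lambda-\nu)$, define the rational functions
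\[
p(u)=\omega\Big(u+b-\frac{\nu\tau}u+\frac{\mu\tau}{u-\tau}\Big),\qquad
q(u)=p(\tau/u)=\omega\Big(\frac\tau u+b-\nu u+\frac{\mu u}{1-u}\Big).
\]
Expanding at $u=\infty$ defines $s,x,m_1,m_2$ through
\begin{equation}\label{eq:exp}
q=s-\nu p-\frac xp-\frac{m_1}{p^2}-\frac{m_2}{p^3}+O(p^{-4}),
\end{equation}
and gives
\begin{equation}\label{eq:par}
x=X/Y,\qquad s=\Delta Y^{-1/2},\qquad m_1=\tau QY^{-3/2}.
\end{equation}
Moreover $p(1)=0$, and $pq\to1-x$ as $u\to1$.

Near $\lambda=\infty$ we use the coordinate $\eta=1/(\lambda\tau)$. The map $(\eta,\tau,\nu)\mapsto(x,s^{-2},\nu)$ is analytic at the origin, and its Jacobian matrix there is the identity.

\begin{lemma}\label{le:par}
For small $\eta,\tau>0$ and small $|\nu|$,
\begin{equation}\label{eq:c01}
c_0=m_1/x,\qquad c_1=m_2/x^2-m_1^2/x^3.
\end{equation}
\end{lemma}

\begin{proof}
In Theorem~\ref{te:2mm} take $f=1-\nu^2$ and $t_d=fxs^{-d}+\nu\one_{d=2}$. Smooth out the vertices of degree two that carry the weight $\nu$. This produces coloured maps in which edges of types $0$ and $1$ have weights $\nu/f$ and $1/f$. By Euler's formula, $F_k=fI_k$.

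We claim that $\fa=q+\nu p$ and $\fb=p+\nu q$, with $\zeta=(u-\tau)/(r(u-1))$. The involution $u\mapsto\tau/u$ becomes $\zeta\mapsto1/\zeta$ and exchanges these two functions. The circle $|u|=r$ becomes $|\zeta|=1$. The only pole of $q+\nu p$ outside this circle is the simple pole at $u=1$, that is, at $\zeta=\infty$. Near the circle, $q+\nu p-\zeta$ is uniformly small, while $s$ is large. By the argument principle, $s-\fa$ therefore has exactly one zero outside the circle. By~\eqref{eq:exp} this zero is $u=\infty$.

The left side of~\eqref{eq:2mm} equals $f\,(p-x/(s-\fa))$. By~\eqref{eq:exp} it has no pole at $u=\infty$, so it is holomorphic for $|\zeta|\ge1$. As $\zeta\to\infty$ it is equivalent to $f\,((1-x)/\fa+x/\fa)=f/\fa$. Thus~\eqref{eq:2mm} holds. For small $\nu$ and $1/s$, these equations define a contraction of a small ball around $\zeta$ in the algebra of absolutely convergent Laurent series on the circle. Its fixed point depends analytically on the parameters, so it is the sum of the formal solution. This proves the claim.

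Since $\fb=\nu\fa+fp$, we get $I_k=\frac1{2\pi i}\oint\fa^kp\,d\fa$, and hence
\[
c_j=\frac1{2\pi i}\oint\frac{p\,d\fa}{(s-\fa)^{j+1}},\qquad j=0,1.
\]
The only pole outside the circle is $u=\infty$. So $c_j$ is the coefficient of $\epsilon^j$ in the expansion of $p$ in the local coordinate $\epsilon=s-\fa=x/p+m_1/p^2+m_2/p^3+\cdots$. Inverting this series gives~\eqref{eq:c01}.
\end{proof}

From now on, \eqref{eq:yD}, \eqref{eq:par} and \eqref{eq:c01} define $x,y,D$ as rational functions of $\theta$. In particular,
\begin{equation}\label{eq:y1}
y_0=\nu y_1,\qquad y_1=\frac{\tau^2Q^2}{X^2Y}.
\end{equation}
We write $\Pi(\theta)=(x,D_0,D_1)$.

\begin{lemma}\label{le:start}
Near $(\eta,\tau,\nu)=(0,\frac12,0)$, the map $\Pi$ is an analytic diffeomorphism onto a neighbourhood of $(0,0,1)$, and~\eqref{eq:id} holds.
\end{lemma}

\begin{proof}
Near the segment $\eta=\nu=0$, $0\le\tau\le\frac12$, the functions $x$ and $y$ are analytic, with
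\[
x=\eta(1-\tau)(1-\nu\tau)+O(\eta^2),\qquad y=(\nu\tau,\tau)+O(\eta).
\]
The series $T$ is analytic near $\{x=0\}$ and vanishes there. So near $\{x=0,|y_i|<1\}$, Equation~\eqref{eq:id} has an analytic solution $D(x,y)$ with $D_i(0,y)=y_i/(1-y_i)$. By Lemma~\ref{le:par}, it agrees with the rational function $D(\theta)$ on an open set close to one end of the segment. Hence they agree near the whole segment. At the other end, both $(\eta,\tau,\nu)\mapsto(x,y)$ and $(x,y)\mapsto(x,D)$ are local diffeomorphisms.
\end{proof}

\subsection{The critical surface}

Let $\lambda_c=(1+\nu)(1+r)/(1-r)$. Among the parameters with $|\nu|<1$, $0<\tau<1$ and $X,Y,Q>0$, let $\Omega$ be the set where $\lambda>\lambda_c$ and let $\Sigma$ be the set where $\lambda=\lambda_c$. Differentiating~\eqref{eq:par} gives
\begin{equation}\label{eq:jac}
\frac{\partial(x,s)}{\partial(\lambda,\tau)}=\frac{\big(\lambda(1-r)-(1+\nu)(1+r)\big)\big(\lambda(1+r)-(1+\nu)(1-r)\big)\big(\lambda(1-\nu\tau)^2+(1-\nu)(1+\nu\tau)^2\big)}{2Y^{5/2}}.
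\end{equation}
This is positive on $\Omega$ and has a simple zero along $\Sigma$. On $\Sigma$ we have $\mu=(1+\nu)(1+r)^2$, and the vector
\[
v=-\frac{4r\lambda}{(1+r)^2}\,\partial_\lambda+\frac{2r^2(1-r)}{1+r}\,\partial_\tau
\]
satisfies
\begin{equation}\label{eq:v}
v\log X=v\log Y=2\,v\log\Delta=-\frac{4r}{1+r},\qquad v\mu=-2r(2+r)(1+\nu),\qquad v\log\frac{\lambda}{\lambda_c}=-\frac{6r}{(1+r)^2}.
\end{equation}
So $v$ spans the kernel of the differential of $\theta\mapsto(x,s,\nu)$, and it is transversal to $\Sigma$.

\begin{lemma}\label{le:var}
Near every point of $\Omega\cup\Sigma$ the following hold.
\begin{enumerate}
\item The differential $d(x,y_0,y_1)$ is an invertible analytic matrix times $d(x,s,\nu)$.
\item There are an analytic $2\times2$ matrix $\Lambda(\theta)$ and an analytic vector $\Lambda_0(\theta)$ with $dD=\Lambda\,dy+\Lambda_0\,dx$.
\item On $\Sigma$ we have $v\Lambda\ne0$.
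\end{enumerate}
\end{lemma}

\begin{proof}
We use the variational formula familiar from matrix models. Let $\delta$ be a derivative with respect to $\theta$ at fixed $u$, and consider the rational differential $\chi=\delta q\,dp-\delta p\,dq$ in the variable $u$. Where $q$ is a function of $p$ and $\theta$, it equals $(\delta q)|_p\,dp$. By~\eqref{eq:exp}, near $u=\infty$,
\begin{equation}\label{eq:chi}
\chi=\Big(\delta s-p\,\delta\nu-\frac{\delta x}p-\frac{\delta m_1}{p^2}-\frac{\delta m_2}{p^3}+\cdots\Big)dp.
\end{equation}
Near $u=1$ we have $q=(1-x)/p+O(1)$, so $\chi$ has at most a simple pole there, with residue $-\delta x$. (We may assume $x\ne1$, since we are proving an identity between algebraic functions.) Exchanging $p$ and $q$ gives the principal parts at $u=0$ and $u=\tau$, and there are no other poles. Consequently
\[
\chi=d\big(\varphi(u)-\varphi(\tau/u)\big)-\delta x\Big(\frac1u+\frac1{u-1}-\frac1{u-\tau}\Big)du,\qquad \varphi(u)=\omega(\delta s-\omega b\,\delta\nu)u-\tfrac12\omega^2\delta\nu\,u^2.
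\]
Comparing with~\eqref{eq:chi} shows that $dm_1$ and $dm_2$ are linear combinations of $dx,ds,d\nu$. The coefficients are polynomials in $\theta$ and $\omega^{\pm1}$, so they are analytic across $\Sigma$.

For $\delta x=\delta\nu=0$ we have $\chi=\omega\,\delta s\,d(u-\tau/u)$. Since $p=\omega(u+b+\tau(\mu-\nu)/u+\cdots)$, the comparison gives
\[
\delta m_1=-\Gamma\,\delta s,\qquad \Gamma=\tau(1+\mu-\nu)/Y>0.
\]
Therefore $d(x,m_1,\nu)$ is an invertible analytic matrix times $d(x,s,\nu)$. As $y=(\nu,1)\,m_1^2/x^2$ with $x,m_1>0$, the first claim follows. The second follows because $D$ is an analytic function of $x,s,\nu,m_1,m_2$.

The last equation of~\eqref{eq:yD} expresses $s$ through $x,y,D$. Hence the derivative $\partial s/\partial m_1=-1/\Gamma$ at fixed $x,\nu$ is a function of $x,y,D,\Lambda$. The vector $v$ annihilates $x$, $y$ and $D$. So $v\Lambda=0$ would imply $v\Gamma=0$. But~\eqref{eq:v} gives $v\log(\tau/Y)=2$, and thus
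\[
v\Gamma=\frac\tau Y\big(2(1+\mu-\nu)-2r(2+r)(1+\nu)\big)=\frac{4\tau}Y\neq0.\qedhere
\]
\end{proof}

\section{The singularity of the $3$-connected series}\label{sec:sing}

Let $\cC$ be the set of points of $[0,\infty)^3$ that are strictly smaller, in each coordinate, than some point at which $T_0$ and $T_1$ converge. Its positive part is open, and convex in logarithmic coordinates. Put $a_i=(1+D_i)^{-2}$ and $W=S+T$. With primes denoting Jacobian matrices in $D$, define the symmetric matrix
\begin{equation}\label{eq:M}
M=\frac{\partial y}{\partial D}=\diag(a)-W'=U^{-1}-\diag(1-a)-T'.
\end{equation}
Here $U=\left(\begin{smallmatrix}U_0&U_1\\U_1&U_0\end{smallmatrix}\right)$ is the matrix of multiplication by $(1+xD)^2$. Thus $U_0=(1+xD_0)^2+x^2D_1^2$ and $U_1=2xD_1(1+xD_0)$.

We call a path $P=(x,D_0,D_1):[0,\rho)\to\cC$ \emph{admissible} if it starts at $(0,0,1)$, its coordinates are continuous and strictly increasing, and along it
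\[
1+xD_->0,\qquad N_0\ge0,\qquad y_0\le0.
\]

\begin{theorem}\label{te:core}
Every admissible path has a finite limit $P^*=(x^*,D^*)$, at which $T$ converges and $x^*D^*_+<1/2$. The matrix $M$ is positive definite along the path and has a positive definite limit. There are functions $T^a,T^b,\cT^a,\cT^b,h$, analytic near $P^*$, such that at all points of $\cC$ near $P^*$ we have $h>0$ and
\[
T=T^a+T^b\,h^{3/2},\qquad \cT=\cT^a+\cT^b\,h^{5/2}.
\]
Moreover, one of the following holds.
\begin{enumerate}
\item[(i)] $T^b$ and $\cT^b$ vanish identically.
\item[(ii)] At $P^*$ we have $h=0$, $T^b\ge0$ and $\nabla h\le0$ coordinatewise, and neither $T^b$ nor $\nabla_Dh$ is zero.
\end{enumerate}
\end{theorem}

\subsection{Consequences of positivity}

Write $\one=(1,1)$, and denote the scalar product by a dot.

\begin{lemma}\label{le:apriori}
Consider a point of an admissible path at which $M$ is positive definite. Put $\ell_\pm=1+xD_\pm$. Then
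\[
\ell_+^2+\ell_+^{-2}\le8/3,\qquad 2/3<\ell_-\le\ell_+<3/2,\qquad y_0+y_1\ge1/80.
\]
\end{lemma}

\begin{proof}
Test~\eqref{eq:M} against the vector $(U_1,U_0)$, which is the second column of $U$. This gives $U_0\ge(1-a_1)U_0^2$. Since $D_1\ge1$, we get $(\ell_+^2+\ell_-^2)/2=U_0\le4/3$. Also $1/\ell_++1/\ell_-=2-2xN_0\le2$, so $\ell_+\ell_-\ge1$. The first two claims follow.

Since $N_1=D_1/(\ell_+\ell_-)>0$, the pairs $N$ and $S=xND$ are nonnegative. Differentiating $S=xD^2/(1+xD)$ gives
\begin{equation}\label{eq:S}
x\,\partial_xS=xN^2,\qquad S'D=S+xN^2.
\end{equation}
In particular $W'D\ge0$. Using $xN_+^2=S_+/\ell_+$ and~\eqref{eq:euler}, we get $\one\cdot W'D\ge\frac53W_+$. Also $\one\cdot W'\one\ge2(1-\ell_+^{-2})\ge0$. As $a_iD_i+a_iD_i^2=\alpha_i$, it follows that
\[
0\le(\one+2D)\cdot M(\one+2D)\le a_0+a_1+4\alpha_+-4\,\one\cdot W'D\le\tfrac54+4\alpha_+-\tfrac{20}3W_+.
\]
Hence $y_+=\alpha_+-W_+\ge\frac25\alpha_+-\frac3{16}\ge\frac1{80}$, because $\alpha_1\ge\frac12$.
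\end{proof}

Together with $y_0\le0$ and $y_1\le\alpha_1<1$, the lemma shows that $y_1\ge1/80$ and $-79/80\le y_0/y_1\le0$.

\begin{lemma}\label{le:compact}
For any $x_0>0$, the points of $\Omega$ with $-79/80\le\nu\le0$, $x_0\le x\le1/2$ and $y_1\ge1/80$ lie in a compact subset of $\Omega\cup\Sigma$.
\end{lemma}

\begin{proof}
At these points $\mu\ge(1+\nu)(1+r)^2\ge\max\{1/80,\,1+\nu,\,4\tau(1+\nu)\}$. Hence
\[
\mu/2\le X\le2\mu,\qquad Y\ge2X\ge1/80,\qquad Q\le(\lambda+7)X.
\]
Suppose that $\lambda\to\infty$ along a sequence of such points. Then $\tau\lambda^2\sim Y\le2\lambda/x_0$, so $\tau\to0$. By~\eqref{eq:y1}, $y_1\le\tau(1+o(1))\to0$, a contradiction. Thus $\lambda$ is bounded. The lower bounds on $\mu$, $Y$ and $y_1$ now keep $1-\tau$, $\tau$ and $Q$ away from zero.
\end{proof}

\subsection{A proof of Theorem~\ref{te:core}}

\emph{Lifting the path.} Let $z_1\le\rho$ be maximal such that on $(0,z_1)$ there is a continuous path $\theta(z)\in\Omega$ with the following properties. It starts in the neighbourhood of Lemma~\ref{le:start}, it satisfies $\Pi(\theta(z))=P(z)$, and~\eqref{eq:id} holds near each $\theta(z)$. By Lemma~\ref{le:start}, $z_1>0$.

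Differentiating~\eqref{eq:id} at fixed $x$ gives $M\Lambda=I$. So $M$ is invertible on $(0,z_1)$. Since $M=\diag(1,1/4)$ at $z=0$, it is positive definite on $[0,z_1)$. By Lemmas~\ref{le:apriori} and~\ref{le:compact}, $P(z)$ has a finite limit $P_1$ as $z\uparrow z_1$, and $\theta(z)$ has a cluster point $\theta_1\in\Omega\cup\Sigma$. The matrix $M$ is bounded, because it is positive definite and its diagonal entries are at most $\ell_-^{-2}\le9/4$. Its inverse $\Lambda$ is analytic at $\theta_1$. Hence $\Lambda(\theta_1)$ is positive definite.

By Lemma~\ref{le:var}, near $\theta_1$ the differential $d\Pi$ is therefore an invertible analytic matrix times $d(x,s,\nu)$. If $\theta_1\in\Omega$, then $\Pi$ is a local diffeomorphism at $\theta_1$. If $\theta_1\in\Sigma$, then its Jacobian determinant has a simple zero along $\Sigma$ and its kernel is transversal to $\Sigma$. So $\Pi$ is a Whitney fold: in suitable analytic coordinates it reads $(t,t',t'')\mapsto(t^2,t',t'')$, with $t>0$ on $\Omega$. In both cases $\theta_1$ is isolated in its fibre. The set of cluster points is connected, so $\theta(z)\to\theta_1$.

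\emph{The regular case.} Suppose that $\theta_1\in\Omega$. Then $\alpha-S-y\circ\Pi^{-1}$ continues $T$ analytically to a neighbourhood of $P_1$. If $z_1<\rho$, then $P_1\in\cC$ and the lift could be extended. Hence $z_1=\rho$, and we take $T^b=0$ and $h=1$.

\emph{The singular case.} Suppose that $\theta_1\in\Sigma$. Let $h$ be the first coordinate on the target of the fold, so that $h\circ\Pi=t^2$. The function $T=\alpha-S-y$ is analytic in $\theta$. By Lemma~\ref{le:var}, so are its first derivatives with respect to $x$ and $D$. Thus its odd part in $t$ is divisible by $t^3$, and
\[
T=T^a+T^bh^{3/2}
\]
near the final part of the path. On $\Sigma$ the vector $v$ is a nonzero multiple of $\partial_t$, and $\partial_t(\partial T_i/\partial D_j)=\frac32T_i^b\,\partial h/\partial D_j$. Since $T'=\diag(a)-S'-\Lambda^{-1}$ and $v\Lambda\neq0$, neither $T^b$ nor $\nabla_Dh$ vanishes at $P_1$. As $h\downarrow0$,
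\begin{equation}\label{eq:blow}
\partial_j\partial_kT_i=\tfrac34\,T_i^b\,\partial_jh\,\partial_kh\;h^{-1/2}+O(1),
\end{equation}
where $\partial_j,\partial_k$ range over the three variables. So some second derivative of $T$ is unbounded. Hence $P_1\notin\cC$, and again $z_1=\rho$.

The intersection of $\cC$ with a small logarithmic ball around $P_1$ is connected. By~\eqref{eq:blow}, the part of it on which $h>0$ and the formula for $T$ holds has no boundary point in it. So the formula holds on the whole intersection. The left side of~\eqref{eq:blow} is nonnegative. Therefore $T^b\ge0$ at $P_1$, and no two partial derivatives of $h$ have opposite signs.

\emph{Conclusion.} In both cases $P^*=P_1$. The series $T$ converges at $P^*$ because $T\le\alpha-y$ is bounded along the path. The bound $x^*D_+^*<1/2$ follows from the closed inequality in Lemma~\ref{le:apriori}. Since $3$-connected graphs have fewer vertices than edges, $(x^*,\sigma D^*)\in\cC$ for $0<\sigma<1$. In the singular case $h$ is positive at these points, which gives $\nabla h\le0$ and $D^*\cdot\nabla_Dh<0$. Finally, by~\eqref{eq:TT},
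\[
\cT(x,D)=\cT(x,\sigma_0D)+\frac{x^2}4\int_{\sigma_0}^1D\cdot T(x,\sigma D)\,d\sigma.
\]
For $\sigma_0<1$ close to $1$, the first term is analytic near $P^*$. In the singular case we may use $h(x,\sigma D)$ as the variable of integration. This gives the stated form of $\cT$. \qed

\section{From $3$-connected components to graphs}\label{sec:proof}

We return to the series of Section~\ref{sec:dec}, with $\kappa\in\{0,1\}$.

\begin{lemma}\label{le:adm}
The path $P(z)=(A(z),D_0\dec z,D_1\dec z)$, $0\le z<\rho$, is admissible.
\end{lemma}

\begin{proof}
The coordinates are strictly increasing and $T\le2H<\infty$ along the path. So the path lies in $\cC$. We have $N_0\ge0$. Since $S$ converges, $|xN_-|\le xN_+<1$, and thus $1+xD_-=(1-xN_-)^{-1}>0$.

It remains to show that $y_0\le0$. Let $F=(S_0+H_0)\dec z$. There are at most as many $h$-networks as rooted maps with networks substituted, so $F\le S_0+T_0$. There are at most as many sets or multisets as sequences, so $1+D_0\le(1-F)^{-1}$ if $F<1$. In any case $\alpha_0\le F\le S_0+T_0$.
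\end{proof}

By Theorem~\ref{te:core}, $x^*=A(\rho)$ and $D^*=D\dec\rho$ are finite. Hence all series of~\eqref{eq:net} converge at $(x^*,\rho)$, and a star denotes their values there.

\subsection{Symmetric $3$-connected components}

Let $\kappa=1$. For a series $F$ with nonnegative integer coefficients and $z>0$, the quantity $F(z^k)^{1/k}$ is an $\ell^k$-norm and so is non-increasing in $k$. Also $\bar D_j\dec z\le D_j\dec z$, because $\bar D_j\dec z$ counts the decorated networks that have a symmetry exchanging the poles. So at $(x^*,D^*,\bar D^*,\rho)$, each factor in the weight of an automorphism is at most the product of the factors that the identity assigns to the same vertices or edges. Recalling the number of automorphisms per map, we obtain
\begin{equation}\label{eq:dom}
\partial H\le T'\,\partial D,\qquad \partial\bar H\le T'\,\partial D
\end{equation}
at this point, for any variation of $(D,\bar D)$ with $0\le\partial\bar D\le\partial D$ and with $x,z$ fixed.

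\begin{lemma}\label{le:sym}
The series $K_i$, $\bar K_i$ and $\cK$ converge in a neighbourhood of $(x^*,D^*,\bar D^*,\rho)$.
\end{lemma}

\begin{proof}
For each type there are at least two decorated networks, and some decorated network has no symmetry exchanging its poles. So there is $\vartheta<1$ with $\bar D_j^*\le\vartheta D_j^*$ and $D_j\dec{\rho^2}^{1/2}\le\vartheta D_j^*$. Every edge whose ends are not both fixed thus gains a factor $\vartheta$ compared with the identity.

An automorphism of a $3$-connected planar graph that fixes a vertex and three of its neighbours preserves the orientation of the sphere, and hence is trivial. So for $\sigma\ne\mathrm{id}$ at most $V\le2E/3$ edges have both ends fixed. Now increase all arguments slightly. The series $A(z^2)$ and $D_j\dec{z^2}$ are continuous at $\rho$, and they control all $k\ge2$. Hence the weight of $\sigma$ is at most $(1+\epsilon)^{V+E}\vartheta^{E/3-1}$ times the weight of the identity at $P^*$, with $\epsilon$ as small as we like. Since $T$ converges at $P^*$, the claim follows.
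\end{proof}

\subsection{Excluding branch points}

We regard~\eqref{eq:net} as a system $\mathbf N=\Phi(x,\mathbf N,z)$ for $\mathbf N=(N,\bar N)$, or for $\mathbf N=N$ if $\kappa=0$. The series $\Phi$ has nonnegative coefficients. Let $J$ be its Jacobian matrix in $\mathbf N$ at $(x^*,\mathbf N^*,\rho)$.

\begin{lemma}\label{le:J}
The spectral radius of $J$ is less than $1$.
\end{lemma}

\begin{proof}
All quantities are evaluated at the starred point. The matrix $M$ is positive definite and its off-diagonal entries are nonpositive. So $w=M^{-1}\one$ is a positive vector. Put $v=U^{-1}w$. By~\eqref{eq:M} and $1-a_i\ge\alpha_i$,
\begin{equation}\label{eq:vw}
v_i>\alpha_iw_i+(T'w)_i\ge0.
\end{equation}
Consider the variation $\partial N=\partial\bar N=v$. Then $\partial D=w$ and $\partial S=w-v$. Moreover
\[
\partial\bar S_i=A(\rho^2)D_+\dec{\rho^2}\,v_i\le x^2(D_0^2+D_1^2)v_i\le(U_0-1)v_i\le(w-v)_i,
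\]
so $\partial\bar D\le w$. By~\eqref{eq:dom} and $\bar D\le D$, the right sides of the equations for $N_i$ and $\bar N_i$ both vary by at most
\[
D_i(w-v)_i+(1+D_i)(T'w)_i.
\]
By~\eqref{eq:vw} this is less than $v_i$. So the nonnegative matrix $J$ strictly decreases a positive vector. For $\kappa=0$, omit the barred series.
\end{proof}

\begin{lemma}\label{le:beta}
We have $x^*\,\partial_x\beta(x^*,\rho)<1$.
\end{lemma}

\begin{proof}
Let $0<z<\rho$ and $x=A(z)$, and put $w=x\,\partial_xD(x,z)$, which is finite. A decorated $h$-network with a marked inner vertex arises from a rooted map in which either a vertex is marked or one edge carries a marked network. Therefore $x\,\partial_xH\le x\,\partial_xT+T'w$. Differentiating $\log(1+D_i)$ in~\eqref{eq:net}, and using~\eqref{eq:euler} and~\eqref{eq:S}, we get
\[
\frac{w_i}{1+D_i}\le(W'w)_i+(W'D)_i.
\]
Substitute $W'=\diag(a)-M$ and use $(1+D_i)^{-1}-a_i=a_iD_i$. This gives
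\[
a_iD_i(w_i-1)\le-(Mw)_i-(MD)_i.
\]
Multiply by $w_i$ and sum over $i$. Since $M$ is positive definite and $W'D\ge0$,
\[
\sum_ia_iD_i(w_i^2-w_i)\le-w\cdot Mw-w\cdot MD\le\tfrac14D\cdot MD\le\tfrac14\sum_ia_iD_i^2.
\]
Thus $\sum_ia_iD_i(w_i-\frac12)^2\le\alpha_+/4\le\frac12$. As $D_1\ge1$, we have $a_1D_1\ge1/(4D_1)$. Hence
\[
w_1\le\tfrac12+\sqrt{2D_1}\le2D_1.
\]

The series $\partial_x\beta$ counts decorated blocks with a root and a second marked vertex. Unless the block is $K_2$, the root has a neighbour other than the marked vertex. Deleting the edge to this neighbour leaves a network of type $1$ with non-adjacent poles, one decorated pole, and a marked inner vertex. Networks of type $1$ with non-adjacent poles are counted by $(D_1-1)/2$. So $\partial_x\beta\le1+w_1/2$, and
\[
x\,\partial_x\beta\le x(1+D_1)\le2xD_1.
\]
Let $z\uparrow\rho$ and use $x^*D_+^*<1/2$.
\end{proof}

\subsection{Singular expansions}

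Suppose that alternative (i) of Theorem~\ref{te:core} holds. By Lemmas~\ref{le:sym} and~\ref{le:J} and the implicit function theorem, $\mathbf N$ is analytic at $(x^*,\rho)$. Since $x^*N_+^*<1$, Lemma~\ref{le:diss} shows that $\beta$ is analytic there too. By~\eqref{eq:block} and Lemma~\ref{le:beta}, $A$ is then analytic at $\rho$. This contradicts Pringsheim's theorem. Hence alternative (ii) holds.

\begin{lemma}\label{le:B}
There are analytic functions $R(z)$ near $\rho$ and $B^a,B^b$ near $(x^*,\rho)$ such that
\[
B(x,z)=B^a(x,z)+B^b(x,z)\,(R(z)-x)^{5/2}
\]
for real $x<x^*$ and $z<\rho$ near this point. Moreover $R(\rho)=x^*$, $R'(\rho)\le0$ and $B^b(x^*,\rho)\ne0$.
\end{lemma}

\begin{proof}
Replace $h^{3/2}$ by $t^3$ in $\Phi$, with $t$ a new variable. At $t=0$ and the starred point, the Jacobian matrix is still $J$. So the system has a unique analytic solution
\[
\mathbf N(x,z,t)=\mathbf N^0(x,z)+\mathbf N^3(x,z)t^3+O(t^4)
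\]
near $(x^*,\rho,0)$. For real $x<x^*$ and $z<\rho$, the true series equals this solution at $t=\sqrt h$.

The matrix $(I-J)^{-1}\ge I$ is nonnegative. Hence, at $(x^*,\rho)$, the derivatives of $\mathbf N^0$ in $x$ and $z$ are nonnegative. So is $\mathbf N^3$, and its unbarred part is nonzero because $T^b\neq0$. Since $D=N/(1-xN)$ and $U$ has positive entries, the corresponding coefficients of $D$ satisfy $\partial_xD^0>0$, $\partial_zD^0\ge0$ and $D^3>0$ in both coordinates.

By (ii), the function $h(x,D^0(x,z))$ therefore has a negative derivative in $x$ and a nonpositive derivative in $z$. Solving $t^2=h(x,D(x,z,t))$ for $x$ gives
\[
x=R(z)-k(z)t^2+O(t^3),\qquad k(\rho)>0,\quad R(\rho)=x^*,\quad R'(\rho)\le0.
\]
Thus $t$ is an analytic function of $z$ and $\xi=\sqrt{R(z)-x}$. All series of~\eqref{eq:net} are analytic in $(\xi,z)$ and have no term linear in $\xi$. The coefficient of $\xi^3$ in $D_1$ is positive at $z=\rho$.

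By Lemma~\ref{le:diss} and Theorem~\ref{te:core}, $B$ and $\beta$ are analytic in $(\xi,z)$, and $\beta$ has no term linear in $\xi$. Since $\beta=\partial_xB$, the series $B$ has no terms in $\xi$ and $\xi^3$. This is the stated form.

The series $x^2(1+D_1)/2$ counts blocks with an automorphism and a marked oriented edge whose ends are fixed. The series $x\beta$ counts blocks with an automorphism and a marked fixed vertex. By planarity, $x^2(1+D_1)/2\le6x\beta$ coefficientwise. As $\partial_x^2D_1(x,\rho)$ is unbounded for $x\uparrow x^*$, so is $\partial_x^2\beta(x,\rho)$. Hence $B^b(x^*,\rho)\ne0$.
\end{proof}

In particular $\beta(\cdot,\rho)$ is singular at $A(\rho)$, so the class is not subcritical.

\subsection{A proof of Theorem~\ref{te:main} and Corollary~\ref{co:frag}}

\emph{Rooted graphs.} Write $A=R(z)-\xi^2$. By Lemma~\ref{le:B}, $\beta=\beta^0(x,z)+\beta^1(x,z)\xi^3$ with analytic $\beta^0,\beta^1$ and $\beta^1(x^*,\rho)\neq0$. The first equation of~\eqref{eq:block} becomes the analytic equation
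\[
\log(R(z)-\xi^2)-\log z-e(z)-\beta=0.
\]
At $(\xi,z)=(0,\rho)$, its derivative in $z$ is
\[
R'(\rho)\,(1/x^*-\partial_x\beta)-1/\rho-e'(\rho)-\partial_z\beta,
\]
which is negative by Lemma~\ref{le:beta}. The coefficient of $\xi$ is zero, the coefficient of $\xi^2$ is $-(1/x^*-\partial_x\beta)<0$, and the coefficient of $\xi^3$ is $-\beta^1\ne0$. Hence
\[
z=\rho-k_2\xi^2-k_3\xi^3+O(\xi^4),\qquad k_2>0,\quad k_3\ne0.
\]
So $\xi$ is an analytic function of $Z=\sqrt{1-z/\rho}$, and
\begin{equation}\label{eq:A}
A(z)=A_0+A_2Z^2+A_3Z^3+\cdots,\qquad A_3\neq0.
\end{equation}

Now let $|z|=\rho$ and $z\neq\rho$. The coefficients of $z$ and $z^2$ in $A$ are positive, so $|A(z)|<x^*$. Consequently $|D_i(A(z),z)|<D_i^*$. So $T$, $\cT$ and $\Phi$ are analytic at the corresponding point, and the entries of the Jacobian matrix are bounded in modulus by those of $J$. Thus $\mathbf N$, $B$ and $\beta$ continue analytically to a neighbourhood of $(A(z),z)$. Since $|A\,\partial_x\beta|<1$ there, $A$ continues analytically to a neighbourhood of $z$. The transfer theorem~\cite[Ch.~VI]{FS} now gives
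\begin{equation}\label{eq:an}
[z^n]A(z)\sim\frac{3A_3}{4\sqrt\pi}\,n^{-5/2}\rho^{-n}.
\end{equation}

\emph{Unrooted graphs.} By~\eqref{eq:block}, $C=A-A(\log(A/z)-e)+B(A,z)$. When we differentiate, the terms containing $A'$ cancel, and we obtain
\[
zC'(z)=A(z)\big(1+ze'(z)\big)+z\,(\partial_zB)(A(z),z).
\]
By Lemma~\ref{le:B} and~\eqref{eq:A}, the right side is analytic in $Z$ and has no linear term. It is also analytic at all other points of the circle $|z|=\rho$. A graph with $n$ vertices has at most $n$ rootings, so $n[z^n]C\ge[z^n]A$. By~\eqref{eq:an}, the coefficient of $Z^3$ in $zC'(z)$ is therefore not zero. It follows that
\[
C(z)=C_0+C_2Z^2+C_4Z^4+C_5Z^5+\cdots,\qquad C_5\ne0,
\]
and that $[z^n]C$ is equivalent to a positive constant times $n^{-7/2}\rho^{-n}$. By~\eqref{eq:block}, $G$ has an expansion of the same form with $G_5=G(\rho)C_5$. Hence $[z^n]G\sim G(\rho)[z^n]C$, where $G(\rho)>1$. This proves Theorem~\ref{te:main}, with $\gamma=1/\rho$ for $\kappa=0$ and $\tilde\gamma=1/\rho$ for $\kappa=1$.

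\emph{Components.} Fix a bipartite planar graph $F$ and let $n>2|F|$. Exactly $\tilde c_{n-|F|}$ unlabelled graphs with $n$ vertices leave $F$ when their largest component is deleted. Their proportion tends to $\rho^{|F|}/G(\rho)$. In the labelled case the number is $c_{n-|F|}\,n!/((n-|F|)!\,|\Aut F|)$, and the proportion tends to $\rho^{|F|}/(|\Aut F|\,G(\rho))$. In both cases the limits sum to $1$ over all isomorphism classes $F$. This proves Corollary~\ref{co:frag}. \qed

\section{The growth constant of labelled bipartite planar graphs}\label{sec:const}

Let $\kappa=0$. By Sections~\ref{sec:sing} and~\ref{sec:proof}, $P^*=\Pi(\theta)$ for some $\theta\in\Sigma$ with $\nu\le0$. Eliminating $T$ between~\eqref{eq:net} and~\eqref{eq:y} shows that the two remaining parameters $r$ and $\nu$ satisfy
\begin{equation}\label{eq:crit}
2\log\frac{1+D_i}{1+i}=\alpha_i+S_i-y_i,\qquad i=0,1.
\end{equation}
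Here $\lambda=\lambda_c$, and $x,y,D$ are given by~\eqref{eq:yD} and~\eqref{eq:par}, with
\[
c_0=\frac{\tau Q}{X\sqrt Y},\qquad c_1=\frac{\tau}{X^3}\Big((\mu-\nu)X^2-\mu^2\nu(1-\tau)^2-\mu(1-\nu^2)(1-\nu\tau^3)\Big).
\]
Give each edge a weight $\varpi$, so that $1+i$ becomes $1+i\varpi$ in~\eqref{eq:net}. The expression
\[
\cT+\frac{x^2}2\sum_i\Big(D_i-(1+D_i)\log\frac{1+D_i}{1+i\varpi}\Big)+\frac14\sum_\pm\Big(\frac{x^2D_\pm^2}2-xD_\pm+\log(1+xD_\pm)\Big)
\]
is stationary in $D$ at the solution of~\eqref{eq:net}. It vanishes at $\varpi=0$, and its derivative in $\varpi$ is $x^2(1+D_1)/(2(1+\varpi))=\partial_\varpi B$. So it equals $B$. Differentiating in $x$ at $\varpi=1$ gives
\[
\beta=\partial_x\cT+x\sum_i\Big(D_i-(1+D_i)\log\frac{1+D_i}{1+i}+\frac{D_iS_i}2\Big),\qquad \gamma=\frac{e^{\beta(x^*)}}{x^*}.
\]
Since $E/3\le V\le2E/3$ for $3$-connected planar graphs, $\partial_x\cT$ lies between $\frac x{12}D\cdot T$ and $\frac x6D\cdot T$.

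The following values come from a numerical solution of~\eqref{eq:crit}. We have not certified them, and we have not proved that the solution is unique. We find $r\approx0.7370$ and $\nu\approx-0.0173$, so that
\[
x^*\approx0.10941,\qquad D^*\approx(0.1238,\,1.0309),\qquad T(P^*)\approx(0.0040,\,0.0011).
\]
Then $\partial_x\cT$ is at most about $3\cdot10^{-5}$ and $\beta(x^*)\approx0.1102$, which gives $\gamma\approx10.205$. The critical value of $\nu$ is negative. So the relevant point lies outside the range in which the Ising model on general maps has positive weights, although all weights are positive at the $3$-connected level.

\end{document}
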